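\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\s}{\sigma}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\bu}{\mathbf u}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Attached steady flows]{Prandtl-Batchelor flows are the only attached steady flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
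We consider steady two-dimensional Navier-Stokes flows in a smooth simply connected domain, driven by an arbitrary positive tangential wall velocity. A solution is called attached if its tangential velocity has a positive lower bound, independent of the viscosity, in a strip slightly wider than the boundary layer. We prove that for small viscosity there is at most one attached solution, and that it is a Prandtl-Batchelor flow. It consists of an Euler flow with constant vorticity and a periodic Prandtl layer, and the constant is given by the Feynman-Lagerstrom criterion. We assume no upper bound on the solution, no convergence and no smallness of the data. On a disk, the Batchelor-Wood formula therefore holds for every attached flow. In an elongated ellipse with constant wall speed, we prove that no steady solution remains attached as the viscosity vanishes.
\end{abstract}

\maketitle

\section{Introduction}

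The theory of Prandtl \cite{P} and Batchelor \cite{B} describes a slightly viscous steady flow which is driven around a closed planar region by a moving wall. It makes three assertions. The vorticity is constant away from the wall. The flow near the wall is a Prandtl boundary layer. The value of the constant is the one for which this layer closes up periodically. The third assertion is the Batchelor-Wood formula \cite{B,W} on a disk and the Feynman-Lagerstrom criterion \cite{FL} on a general domain. The Prandtl-Batchelor (PB) theory is meant as a selection principle, so it should apply to \emph{every} steady solution whose boundary layer does not separate.

The rigorous results are of two kinds. Those of the first kind construct one solution of the predicted form. Periodic Prandtl layers of small amplitude were obtained by Kim \cite{K} on a disk and by Drivas, Iyer and Nguyen \cite{DIN} on general domains. Fei, Gao, Lin and Tao \cite{FGLT} constructed the corresponding Navier-Stokes flows on a disk when the wall velocity is close to a constant. Their method has been extended to annuli and channels \cite{FGLT2,FPZ,JT,PZZ}. In these works the solution is found as a fixed point in a ball which shrinks with the viscosity, and other solutions are not examined. The justifications of steady Prandtl expansions with open streamlines \cite{GZ,GM,GI,GN,IM} also start from a given expansion.

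Results of the second kind assume that the solutions converge strongly in the interior to a regular Euler flow, and deduce that its vorticity is constant. See \cite[Appendix C]{FGLT}, \cite{DIN}, and the recent theorem of Gui, Xie and Xu \cite{GXX}, which needs no hypothesis on the streamlines. These results give neither the boundary layer nor the value of the constant.

In this paper we prove all three assertions, together with uniqueness, from a single one-sided condition which expresses the absence of separation. Let $\Omega\subset\mathbb R^2$ be a bounded, simply connected, $C^\infty$ domain. We consider
\begin{equation}\label{NS}
\bu\cdot\nabla\bu+\nabla p-\e^2\Delta\bu=0,\qquad \nabla\cdot\bu=0,\qquad \bu|_{\p\Omega}=g\,\bt .
\end{equation}
Here $\bt$ is the counterclockwise unit tangent, and $g$ is a smooth positive function of the arc length $s\in\T=\mathbb R/|\p\Omega|\mathbb Z$. Solutions exist for every $\e>0$ \cite{Le}, and all $H^1$ solutions are smooth in $\overline\Omega$. Write $\bu=\nabla^\perp\psi=(\p_2\psi,-\p_1\psi)$ and $\omega=-\Delta\psi$, and let $\bn$ be the inward normal. Then (\ref{NS}) reads
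\begin{equation}\label{vort}
\cE(\psi):=\bu\cdot\nabla\omega-\e^2\Delta\omega=0,\qquad \psi|_{\p\Omega}=0,\qquad \p_{\bn}\psi|_{\p\Omega}=g .
\end{equation}
The Euler flow with unit vorticity is $\bu_*=\nabla^\perp\phi_*$, where $-\Delta\phi_*=1$ and $\phi_*|_{\p\Omega}=0$. Its slip velocity $m(s)=\p_{\bn}\phi_*$ is positive.

Let $d$ be the distance to $\p\Omega$. We fix $y_0>0$ so small that $(s,y)$, with $y=d$, are smooth coordinates on $\{d\le 2y_0\}$, and that on this set
\[
dx=J\,ds\,dy,\qquad J=1-k(s)y\in[\tfrac12,2],\qquad \p_y\phi_*\ge\tfrac12\min m ,
\]
where $k$ is the curvature of the wall. We put $u=\bu\cdot\bt(s)=\psi_y$ and $v=\bu\cdot\bn(s)=-\psi_s/J$. We also fix a smooth cut-off $0\le\chi(y)\le1$, equal to $1$ for $y\le y_0/4$ and to $0$ for $y\ge y_0/2$.

Given $\kappa>0$, we say that a solution of (\ref{NS}) is \emph{$\kappa$-attached} if
\begin{equation}\label{att}
\bu\cdot\bt\ge\kappa\qquad\text{in the strip }\{d\le\e|\log\e|^2\}.
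\end{equation}
Nothing is required outside this strip, and no upper bound is required inside it.

Next we introduce the Prandtl equations. Let $\HH=\T\times[0,\infty)$. Let $\cS$ be the space of smooth functions on $\HH$ which, with all their derivatives, decay faster than any power of the second variable. In the von Mises variable $\s=\psi/\e$, the periodic layer under the Euler flow $a\bu_*$ satisfies
\begin{equation}\label{Pr}
\p_s(Q^2)-Q\,\p_\s^2(Q^2)=a^2(m^2)',\qquad Q|_{\s=0}=g,\qquad Q^2-a^2m^2\in\cS .
\end{equation}
By a solution of (\ref{Pr}) we mean a pair $(a,Q)$, where $a>0$ is a number and $Q>0$ is smooth on $\HH$. The Feynman-Lagrerstrom criterion is the requirement that the limiting vorticity be the first member of such a pair. In the variable $Y=y/\e$ the layer is given by
\begin{equation}\label{Psi0}
\p_Y\Psi_0=Q(s,\Psi_0),\qquad \Psi_0(s,0)=0,\qquad u_p(s,Y)=\p_Y\Psi_0-am .
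\end{equation}

Our main result is the following.

\begin{Theorem}\label{main}
Let $\Omega$ and $g>0$ be as above. Then (\ref{Pr}) has at most one solution. For every $\kappa>0$ there exist $\e_0,C>0$ such that the following holds for $0<\e<\e_0$.

{\rm(i)} If (\ref{Pr}) has no solution, then no solution of (\ref{NS}) is $\kappa$-attached.

{\rm(ii)} If (\ref{Pr}) has a solution $(a,Q)$, then at most one solution of (\ref{NS}) is $\kappa$-attached. It satisfies
\[
\Big\|\bu-a\bu_*-\chi(y)\,u_p\Big(s,\frac y\e\Big)\bt\Big\|_{L^\infty(\Omega)}\le C\e ,
\]
and $\|\omega-a\|_{L^\infty(\Omega')}\le C(\Omega')\e$ for every $\Omega'\Subset\Omega$.
\end{Theorem}

\begin{Corollary}\label{disk}
Let $\Omega$ be the unit disk and let $g>0$ be any smooth function. As $\e\to0$, every family of $\kappa$-attached solutions converges, locally uniformly in $\Omega$, to the rigid rotation with angular velocity
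\[
\Big(\frac1{2\pi}\int_0^{2\pi}g^2\,ds\Big)^{\frac12}.
\]
When $g$ is close to a constant and $\e$ is small, there is no $\kappa$-attached solution other than the one constructed in \cite{FGLT}.
\end{Corollary}

Case (i) does occur, and then the conclusion concerns all solutions of (\ref{NS}). We show this for an ellipse with a moving wall, a configuration studied numerically by Riley \cite{R}. For separation at the level of the Prandtl equations, see \cite{DM,SWZ}.

\begin{Theorem}\label{sep}
There exists $b_0>0$ with the following property. Let $0<b<b_0$, $\Omega=\{x_1^2+x_2^2/b^2<1\}$ and $g\equiv1$. Then every family $\bu^\e$ of solutions of (\ref{NS}) satisfies
\[
\limsup_{\e\to0}\ \min_{d\le\e|\log\e|^2}\bu^\e\cdot\bt\le0 .
\]
\end{Theorem}

\begin{Remark}
Case (ii) is not empty when $\kappa$ is small, see Remark \ref{exist}. Theorem \ref{main} does not describe solutions which violate (\ref{att}), and we do not know whether such solutions exist on a disk for arbitrarily small $\kappa$ and $\e$.
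\end{Remark}

We now outline the proof and indicate where its tools come from.

{\bf Step 1: A priori estimates.} Condition (\ref{att}) forces the streamlines $\Gamma_c=\{\psi=c\}$ near the wall to be closed. If $\Omega_c$ is the interior of $\Gamma_c$, we find the exact identity
\[
\frac{d}{dc}\oint_{\Gamma_c}|\bu|^3\,dl=-\int_{\Omega_c}\big(\omega^2+2|\nabla\bu|^2\big)\,dx .
\]
The viscosity does not appear in it, so it bounds the solution in terms of $g$ alone. We then show that the oscillation of $\omega$ in $\Omega_c$ decays exponentially in $c/\e$. This uses the maximum principle for a combination of the Bernoulli function and $\psi\omega$ which goes back to Amick \cite{A}.

{\bf Step 2: Derivation of the Prandtl equations.} We must exclude oscillations along the wall on all scales below $1$. We use the elliptic equation for the direction of the flow, as Hamel and Nadirashvili \cite{HN} and Gui, Xie and Xu \cite{GXX} did for Euler flows. It gives strong convergence in von Mises variables, and the limit solves (\ref{Pr}).

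{\bf Step 3: Construction of the approximate solution.} A nodal domain argument of Sturm type (compare \cite{An}) shows that the solution of (\ref{Pr}) is unique and nondegenerate. We can then carry out a matched expansion $\psi^a$. As in \cite{FGLT}, its Euler part has constant vorticity to all orders.

{\bf Step 4: Nonlinear stability estimate.} Step 2 gives convergence only in the mean and with no rate, so the quadratic terms cannot be treated as a perturbation. We prove instead the nonlinear inequality
\[
\|\nabla^2(\psi-\psi^a)\|_2\le\e^{-7}\|\cE(\psi)-\cE(\psi^a)\|_2 .
\]
The main point is to write the boundary layer as a function of $s$ and $\psi^a$, and to evaluate this function at the unknown $\psi$. All the singular terms which contain the normal velocity then cancel exactly. The resulting multiplier is a nonlinear version of the quotients used in \cite{GZ,GN}. The proof is by contradiction. For a linear estimate, a contradiction argument is also used in \cite{JT}.

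Section 2 contains Steps 1 and 2, and Sections 3 and 4 contain Steps 3 and 4. Theorem \ref{main} and Corollary \ref{disk} are proved in Section 5, and Theorem \ref{sep} in Section 6. The nodal domain argument is in the Appendix.

Throughout, $\e$ is small, constants are independent of $\e$, and $\|\cdot\|_2$ is the norm of $L^2(\Omega)$. We use the following standard facts on uniformly parabolic equations. Bounded weak solutions of smooth quasilinear equations in divergence form, with smooth Dirichlet data, are smooth, and nonnegative subsolutions satisfy the local $L^2$-$L^\infty$ estimate \cite{LSU}. Solutions of $f_s=Df_{\s\s}$ satisfy the H\"older estimate and the Harnack inequality, with constants depending only on $\inf D$ and $\sup D$ \cite{KS}.

\section{A priori estimates of attached flows}

In this section $\psi$ solves (\ref{vort}) and
\begin{equation}\label{h}
u\ge\kappa\quad\text{for }0\le y\le h,\qquad\text{where }\ \e|\log\e|^2\le h\le y_0 .
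\end{equation}
The constants do not depend on $h$. Put $q=|\bu|$, $c_*=\kappa h$ and $\cL=\bu\cdot\nabla-\e^2\Delta$. For $0\le c\le c_*$, the set $\Gamma_c=\{y\le h,\ \psi=c\}$ is a smooth closed graph over the wall. It encloses a simply connected domain $\Omega_c$, and
\[
\Omega\setminus\Omega_c\subset\{d\le c/\kappa\}.
\]
A cut-off function of $\psi$ is always extended to $\Omega_{c_*}$ by its value on $\Gamma_{c_*}$.

\subsection{An identity on closed streamlines}

\begin{Lemma}\label{Kid}
The function $K(c)=\oint_{\Gamma_c}q^3\,dl$ satisfies $K'(c)=-\int_{\Omega_c}(\omega^2+2|\nabla\bu|^2)\,dx$.
\end{Lemma}

\begin{proof}
Let $\nu=\nabla\psi/q$ be the inward normal of $\Omega_c$. Multiplying (\ref{vort}) by $\psi-c$ and integrating over $\Omega_c$, we get $\int_{\Omega_c}(\psi-c)\Delta\omega\,dx=0$, that is,
\[
\int_{\Omega_c}\omega^2dx=\oint_{\Gamma_c}q\,\omega\,dl .
\]
Since $2\det\nabla^2\psi=\dv(\Delta\psi\,\nabla\psi-\nabla^2\psi\,\nabla\psi)$, we also have
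\[
2\int_{\Omega_c}\det\nabla^2\psi\,dx=\oint_{\Gamma_c}q\,(\omega+\psi_{\nu\nu})\,dl .
\]
Finally $K(c)=-\int_{\Omega_c}\dv(q^2\nabla\psi)\,dx$, so the coarea formula gives
\[
K'(c)=\oint_{\Gamma_c}q\,(-\omega+2\psi_{\nu\nu})\,dl=\int_{\Omega_c}\big(4\det\nabla^2\psi-3\omega^2\big)dx .
\]
It remains to use $2\det\nabla^2\psi=\omega^2-|\nabla\bu|^2$.
\end{proof}

Thus $K(c)+c\int_{\Omega_c}\omega^2dx\le K(0)=\int_\T g^3ds$. Since $q\ge\kappa$ on $\Gamma_c$, there is a constant $M$ such that
\begin{equation}\label{basic}
\oint_{\Gamma_c}q\,dl\le M,\qquad \int_{\Omega_c\setminus\Omega_{c+r}}q^4dx\le Mr,\qquad \int_{\Omega_c}\omega^2dx\le\frac Mc .
\end{equation}

\subsection{Vorticity estimate}

The next lemma does not use (\ref{vort}). It holds for any smooth $\psi$ which vanishes on the wall and satisfies (\ref{h}) and the first inequality in (\ref{basic}).

\begin{Lemma}\label{scalar}
Let $\theta\in C^\infty(\overline{\Omega_c})$ satisfy $\cL\theta=0$, and let $r>0$, $\mu\in\mathbb R$. Then, as long as the levels involved do not exceed $c_*$,
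\begin{align}
\|\nabla\theta\|_{L^2(\Omega_{c+r})}&\le2r^{-1}\|q(\theta-\mu)\|_{L^2(\Omega_c\setminus\Omega_{c+r})},\label{cacc}\\
\osc_{\Omega_{c+2r}}\theta&\le\sqrt{2M}\,\e^2r^{-\frac32}\|\nabla\theta\|_{L^2(\Omega_c)},\label{osc}\\
\|\nabla\theta\|_{L^2(\Omega_{c+3r})}&\le3M\e^2r^{-2}\|\nabla\theta\|_{L^2(\Omega_c)}.\label{decay}
\end{align}
\end{Lemma}

\begin{proof}
For (\ref{cacc}) we multiply by $(\theta-\mu)\eta(\psi)^2$, where $\eta$ increases linearly from $0$ to $1$ on $[c,c+r]$. The transport term vanishes.

The field $\theta\bu-\e^2\nabla\theta$ is divergence free, so it equals $\nabla^\perp H$ for some function $H$ on $\Omega_c$. Its normal component on a streamline comes from the second term only. Hence
\[
\osc_{\Gamma_{c'}}H\le\e^2\oint_{\Gamma_{c'}}|\nabla\theta|\,dl .
\]
Fix $c'\in(c,c+r)$ and put $G=H-(\psi-c')\theta$. Then $\nabla^\perp G=-(\psi-c')\nabla^\perp\theta-\e^2\nabla\theta$. Solving for $\nabla^\perp\theta$ and taking the divergence, we obtain
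\[
\dv\frac{\e^2\nabla G-(\psi-c')\nabla^\perp G}{\e^4+(\psi-c')^2}=0 .
\]
So $G$ obeys the maximum principle, and $\osc_{\Omega_{c'}}G=\osc_{\Gamma_{c'}}H$. On $\Gamma_{c'+r}$ we have $r\theta=H-G$. By the maximum principle for $\theta$,
\[
r\osc_{\Omega_{c+2r}}\theta\le r\osc_{\Gamma_{c'+r}}\theta\le\e^2\oint_{\Gamma_{c'}\cup\Gamma_{c'+r}}|\nabla\theta|\,dl .
\]
Integration in $c'$ gives $r^2\osc_{\Omega_{c+2r}}\theta\le\e^2\int_{\Omega_c\setminus\Omega_{c+2r}}q|\nabla\theta|\,dx$. Since $\int_{\Omega_c\setminus\Omega_{c+2r}}q^2dx\le2Mr$, we get (\ref{osc}). Inequality (\ref{decay}) follows from (\ref{osc}) and from (\ref{cacc}) at the level $c+2r$.
\end{proof}

Let $a_\e$ be the mean of $\omega$ over $\Omega_{c_*}$. Since $\int_{\Omega_{c_*}}\omega\,dx=\oint_{\Gamma_{c_*}}q\,dl$, we have $C^{-1}\le a_\e\le C$.

\begin{Lemma}\label{vorticity}
There is $\gamma>0$ such that, for $0<\s_0\le1$ and $\s_0\e\le c\le c_*$,
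\[
\e\|\omega-a_\e\|_{L^\infty(\Omega_c)}+\e^{\frac32}\|\nabla\omega\|_{L^2(\Omega_c)}\le C(\s_0)\,e^{-\gamma c/\e}.
\]
\end{Lemma}

\begin{proof}
Put $O(c)=\e\|\omega-a_\e\|_{L^\infty(\Omega_c)}$, so that $O(c)\le\e\osc_{\Omega_c}\omega$. Let $\s_0\e/4\le c<c+3r\le\s_0\e$. By (\ref{basic}), $\int_{\Omega_c\setminus\Omega_{c+r}}q^2|\omega-a_\e|\,dx\le C$. Hence (\ref{cacc}) and (\ref{osc}) give
\[
\|\nabla\omega\|_{L^2(\Omega_{c+r})}\le Cr^{-1}\e^{-\frac12}O(c)^{\frac12},\qquad O(c+3r)\le C(\e/r)^{\frac52}O(c)^{\frac12}.
\]
For $c_j=(1+2^{-j})\s_0\e/4$ this yields $O(c_j)\le C(\s_0)2^{5j/2}O(c_{j+1})^{1/2}$. For fixed $\e$ the numbers $O(c_j)$ are bounded, so iteration gives $O(\s_0\e/2)\le C(\s_0)$. This proves the lemma for $c=\s_0\e$. The exponential decay follows by iterating (\ref{decay}) with $r=\sqrt{6M}\,\e$ and then using (\ref{osc}).
\end{proof}

\subsection{Estimates of the Euler part and of the dissipation}

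We recall a consequence of the Rellich identity. If $\rho$ and $\phi$ are smooth and $\rho|_{\p\Omega}=0$, then
\begin{equation}\label{rellich}
\Big|\int_\Omega\Delta\rho\ \nabla^\perp\rho\cdot\nabla\phi\,dx\Big|\le\|\nabla^2\phi\|_{L^\infty}\|\nabla\rho\|_2^2+\frac12\int_{\p\Omega}|\phi_s|\,|\nabla\rho|^2ds .
\end{equation}

\begin{Lemma}\label{outer}
The function $\rho=\psi-a_\e\phi_*$ satisfies $|\rho|\le C\e$ in $\Omega$, and $|\nabla\rho|\le C\e/d$ for $d\ge2\e/\kappa$. Moreover $\|\bu\|_{H^1(\Omega)}\le C\e^{-1/2}$.
\end{Lemma}

\begin{proof}
Outside $\Omega_\e$ we have $0\le\psi\le\e$ and $d\le\e/\kappa$, so $|\rho|\le C\e$ there. In $\Omega_\e$, Lemma \ref{vorticity} and $h\ge\e|\log\e|^2$ give
\begin{equation}\label{lap}
|\Delta\rho|\le C\e^{-1}e^{-\gamma\kappa d/\e}+C\e .
\end{equation}
For a small fixed $\lambda>0$, a multiple of $\e(1-e^{-\lambda\phi_*/\e})+\e\phi_*$ is a barrier. This proves $|\rho|\le C\e$. The bound on $\nabla\rho$ is the interior gradient estimate in balls of radius $d/2$.

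Put $X=\e^{1/2}\|\omega\|_2$. By (\ref{lap}),
\[
\|\nabla\rho\|_2^2\le C\e\int_\Omega|\Delta\rho|\,dx\le C\e(1+X).
\]
Fix a smooth $\phi$, independent of $\e$, with the same boundary data as $\psi$. Multiplying (\ref{vort}) by $\psi-\phi\in H^2_0(\Omega)$, we get
\[
\e^2\int_\Omega\omega^2dx=-\e^2\int_\Omega\omega\,\Delta\phi\,dx+\int_\Omega\Delta\rho\,(a_\e\bu_*+\nabla^\perp\rho)\cdot\nabla\phi\,dx .
\]
Both $\rho$ and $\bu_*\cdot\nabla\phi$ vanish on the wall. So the term with $\bu_*$ equals $a_\e\int\rho\,\Delta(\bu_*\cdot\nabla\phi)\,dx=O(\e)$. With (\ref{rellich}) we obtain $X^2\le C(1+X)$. Finally $\|\psi\|_{H^2}\le C\|\omega\|_2$.
\end{proof}

For $h\le y\le y_0$ the lemma gives $u\ge a_\e\p_y\phi_*-C|\log\e|^{-2}$. Therefore, after decreasing $\kappa$, \emph{we may and do take $h=y_0$ from now on}. We also have
\begin{equation}\label{psid}
\kappa d\le\psi\le C(d+\e)\quad\text{in }\Omega .
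\end{equation}

\subsection{Flatness of the streamlines}

Let $\alpha=\arctan(v/u)$ be the angle between the flow and the wall. For a compact interval $I\subset(0,\infty)$ put $\Sigma_I=\{\psi/\e\in I\}$. By (\ref{basic}), $\int_{\Sigma_I}q^2dx\le C(I)\e$.

\begin{Lemma}\label{flat}
As $\e\to0$, we have $\e\int_{\Sigma_I}q^2|\nabla\alpha|^2dx\to0$ and $\int_{\Sigma_I}|\bu\cdot\nabla\bu|\,dx\to0$.
\end{Lemma}

\begin{proof}
In Cartesian components let $\mathbf A=u_1\nabla u_2-u_2\nabla u_1$. Then
\[
\mathbf A=q^2(\nabla\alpha+k\nabla s),\qquad|\mathbf A|=|\bu\cdot\nabla\bu|,\qquad\dv\mathbf A=\bu\cdot\nabla\omega=\e^2\Delta\omega .
\]
We first need an inequality of Hardy type on $\Omega\setminus\Omega_{c_*}$. The flux of $v^2\nabla\psi/\psi$ out of this set is nonnegative, because $v=0$ on the wall. Hence, with all integrals and norms taken over this set,
\[
\int\frac{q^2v^2}{\psi^2}dx\le\int\frac{\dv(v^2\nabla\psi)}{\psi}dx\le\Big\|\frac{qv}\psi\Big\|_{L^2}\big(\|\omega\|_{L^2}+2\|\nabla v\|_{L^2}\big).
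\]
Lemma \ref{outer} gives $\|qv/\psi\|_{L^2}\le C\e^{-1/2}$, and also $\|q\nabla\alpha\|_{L^2}\le C\e^{-1/2}$.

Given $\lambda>0$, choose $0\le\eta\in C_c^\infty(0,\infty)$ with $\eta=1$ on $I$ and $|\s\eta'(\s)|\le\lambda$. We test the equation for $\mathbf A$ with $\eta(\psi/\e)\alpha$ and get
\[
\int\eta\,q^2|\nabla\alpha|^2dx=-\int\eta\,q^2k\nabla s\cdot\nabla\alpha\,dx+\e^2\int\nabla\omega\cdot\nabla(\eta\alpha)\,dx-\int\alpha\,\mathbf A\cdot\nabla\eta\,dx .
\]
The first two terms on the right are at most $C(\eta)$, by Lemmas \ref{vorticity} and \ref{outer}. Since $q|\alpha|\le2|v|$, the third is at most $2\lambda\|\nabla\bu\|_2\|qv/\psi\|_{L^2}\le C\lambda/\e$. As $\lambda$ is arbitrary, the first assertion follows. The second follows from the first and the Cauchy-Schwarz inequality.
\end{proof}

\subsection{Derivation of the Prandtl equations}

We now use $(s,\s)=(s,\psi/\e)$ as coordinates. Note that $ds\,d\s=\e^{-1}u\,ds\,dy$, $\e\p_y=u\p_\s$ and $\nabla\psi=u\bn-v\bt$. If $\cL\xi=S$ and $\eta\in C_c^\infty(\T\times(0,\infty))$, then integration by parts gives
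\begin{equation}\label{weak}
\iint\xi\,\eta_s\,ds\,d\s=\frac1\e\int_\Omega\Big[\e\nabla\xi\cdot\big(\eta_\s\nabla\psi+\e\eta_s\nabla s\big)-S\eta\Big]dx .
\end{equation}
Like Lemma \ref{scalar}, the next lemma does not use (\ref{vort}).

\begin{Lemma}\label{compact}
Suppose that, along a sequence $\e\to0$, we have $\cL\xi=S$ and
\[
\frac1\e\int_{\Sigma_I}\big(q\xi^2+\e^2|\nabla\xi|^2+|S|\big)dx\le C .
\]
Then the functions $\xi(s,\s)$ are bounded in $L^2(\T;H^1(I))$ and precompact in $L^2(\T\times I)$.
\end{Lemma}

\begin{proof}
The bound follows from the change of variables and $u\ge\kappa$. Take $\eta=\eta_1(s)\eta_2(\s)$ in (\ref{weak}), with $\eta_2$ supported in $I$. We see that $\int\xi\eta_2\,d\s$ is the sum of a function bounded in $W^{1,1}(\T)$ and a function which is $O(\e)$ in $L^2(\T)$. So it is precompact in $L^2(\T)$. By density the same holds for every $\eta_2\in L^2(I)$. We expand $\xi$ in a cosine series on $I$. Each coefficient is precompact, and the tails are uniformly small by the $H^1$ bound.
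\end{proof}

\begin{Proposition}\label{limit}
Suppose that (\ref{NS}) has $\kappa$-attached solutions along a sequence $\e\to0$. Then (\ref{Pr}) has a solution $(a,Q)$ such that, along a subsequence, $a_\e\to a$ and $\bu(s,\e Y)\to\p_Y\Psi_0\,\bt$ in $L^2_{loc}(\HH)$.
\end{Proposition}

\begin{proof}
{\bf Step 1:} {\it Strong convergence.} By Lemmas \ref{vorticity} and \ref{compact} we may assume that $a_\e\to a>0$ and that $\e\omega\to W(s,\s)$ in $L^2_{loc}(\T\times(0,\infty))$. The limit is locally bounded, decays exponentially, and satisfies $W_\s\in L^2(\T\times(1,\infty))$.

By Lemma \ref{outer}, $\p_\s q$ and $\p_\s\alpha$ are bounded in $L^2(ds\,d\s)$. Thus
\begin{equation}\label{trace}
\|q(\cdot,\s)-g\|_{L^2(\T)}+\|\alpha(\cdot,\s)\|_{L^2(\T)}\le C\sqrt\s .
\end{equation}
The identity $\frac12\nabla q^2=\bu\cdot\nabla\bu-\omega\nabla\psi$ and Lemma \ref{flat} show that $\p_\s q^2\to-2W$ in $L^1$ and $\p_\s\alpha\to0$ in $L^2$, on compact subsets of $\{\s>0\}$. Together with (\ref{trace}), this shows that $q^2$ is a Cauchy sequence in $L^1_{loc}(\HH)$ and that $\alpha\to0$ in $L^2_{loc}(\HH)$. Hence
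\[
u\to Q,\quad v\to0\quad\text{in }L^2_{loc}(\HH),
\]
where $Q\ge\kappa$, $Q_\s\in L^2(\HH)$, $Q(\cdot,0)=g$ and $(Q^2)_\s=-2W$.

{\bf Step 2:} {\it The equation.} We pass to the limit in (\ref{weak}) with $\xi=\e\omega$ and $S=0$. The term with $u\bn$ equals $\iint u\,\xi_\s\eta_\s J\,ds\,d\s$, and the other terms on the right tend to zero. So
\begin{equation}\label{Weq}
W_s=(QW_\s)_\s .
\end{equation}
By Lemma \ref{outer} and (\ref{psid}), $|Q-am|\le C/\s$ for large $\s$. Hence $V=Q^2-a^2m^2=2\int_\s^\infty W$ is locally bounded in $\{\s>0\}$ and decays exponentially. By (\ref{Weq}), the distribution $V_s-QV_{\s\s}$ does not depend on $\s$. Testing it with $\eta(s,\s-L)$ and letting $L\to\infty$, we find that it is zero. Thus $V_s=QV_{\s\s}$, both sides being locally in $L^2$, or equivalently
\begin{equation}\label{Qeq}
Q_s=(QQ_\s)_\s+a^2mm'/Q .
\end{equation}

{\bf Step 3:} {\it Regularity.} For large $\Lambda$ put $Q_\Lambda=(a^2m^2+\Lambda)^{1/2}$ and $z(\s)=\int_\T(V-\Lambda)_+ds$. We have
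\[
\tfrac12V_{\s\s}=(Q-Q_\Lambda)_s+a^2mm'\,\frac{Q-Q_\Lambda}{QQ_\Lambda}.
\]
Kato's inequality gives $z''\ge\int_{\{V>\Lambda\}}V_{\s\s}\,ds\ge-C\Lambda^{-3/2}z\ge-z$. Also $z(0+)=z(1)=0$. So $z=0$ on $(0,1)$, and $Q$ is bounded. Then (\ref{Qeq}) is uniformly parabolic, and $Q$ is smooth on $\HH$ with bounded derivatives. By interpolation $V\in\cS$, so $(a,Q)$ solves (\ref{Pr}).

{\bf Step 4:} {\it Return to the variable $Y$.} The height of a streamline is $Y_\e(s,\s)=\int_0^\s u^{-1}d\s'$. It converges in $L^2_{loc}$ to $Y_0=\int_0^\s Q^{-1}d\s'$. Since $\p_Y\Psi_0(s,Y_0)=Q$,
\[
|\bu-\p_Y\Psi_0(s,Y_\e)\bt|\le|\bu-Q\bt|+C|Y_\e-Y_0| .
\]
The last assertion follows, because $dY\le d\s/\kappa$ and $\s\le C(Y+1)$.
\end{proof}

\section{Construction of approximate solutions}

\subsection{Prandtl equations and their uniqueness}

The following lemma is proved in the Appendix. No sign or smallness is imposed on $\beta$.

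\begin{Lemma}\label{sign}
Let $D$ be smooth on $\HH$ with $\inf D>0$ and $D-D_\infty(s)\in\cS$, and let $\beta\in\cS$. Let $f\in C^\infty(\HH)$ satisfy
\[
f_s=Df_{\s\s}+\beta f,\qquad f,f_\s\in L^2(\HH).
\]
If $f(\cdot,0)$ does not change sign, then $f\equiv0$.
\end{Lemma}

\begin{Proposition}\label{uniq}
Problem (\ref{Pr}) has at most one solution.
\end{Proposition}

\begin{proof}
The equation in (\ref{Pr}) is invariant under the scaling
\begin{equation}\label{scal}
(a,Q)\mapsto\big(\lambda a,\ \lambda Q(s,\s/\sqrt\lambda)\big).
\end{equation}
Given two solutions $(a_i,Q_i)$, let $\hat Q_i$ be their images with $\lambda=1/a_i$. Then $f=\hat Q_1^2-\hat Q_2^2\in\cS$ satisfies
\[
f_s=\hat Q_1f_{\s\s}+\frac{(\hat Q_2^2)_{\s\s}}{\hat Q_1+\hat Q_2}\,f,\qquad f(\cdot,0)=(a_1^{-2}-a_2^{-2})g^2 .
\]
By Lemma \ref{sign}, $f=0$. So $a_1=a_2$ and $Q_1=Q_2$.
\end{proof}

\subsection{Linearized Prandtl equations and their solvability}

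In the rest of this section and in Section 4, $(a,Q)$ is a solution of (\ref{Pr}), and $W=-QQ_\s$. The linearization of (\ref{Pr}) with respect to $Q^2$ is
\[
\cP f=f_s-Qf_{\s\s}+\frac{W_\s}Qf .
\]
Differentiating (\ref{scal}) at $\lambda=1$, we find that $f_*=2Q^2+\s W$ satisfies
\begin{equation}\label{fstar}
\cP f_*=2a^2(m^2)',\qquad f_*(\cdot,0)=2g^2,\qquad f_*-2a^2m^2\in\cS .
\end{equation}

\begin{Proposition}\label{linear}
For $r\in\cS$ and $f_0\in C^\infty(\T)$, there exist $f\in\cS$ and $b\in\mathbb R$ such that $\cP f=r$ and $f(\cdot,0)=f_0+bg^2$.
\end{Proposition}

\begin{proof}
We first consider $\cP_0=\p_s-Q\p_\s^2$, with $r$ continuous and rapidly decreasing. Comparison with linear functions of $\s$ shows that $\cP_0$ obeys the maximum principle for bounded functions on each half-cylinder $\{\s\ge L\}$. On this set
\[
\int_L^\infty\min(\s-L,t-L)\,\sup_s|r/Q|(s,t)\,dt
\]
is a barrier, and its size is $O(L^{-j})$ for every $j$. Solving on finite cylinders and passing to the limit, we get a unique bounded solution of $\cP_0f=r$ with given boundary values.

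On $\{\s\ge L\}$ this solution differs by $O(L^{-j})$ from a bounded solution of the homogeneous equation. By the H\"older estimate on large parabolic cylinders, periodicity and the maximum principle, the oscillation of the latter over $\{\s\ge L'\}$ is halved whenever $L'$ increases by a fixed large constant. So $f$ converges rapidly to a constant as $\s\to\infty$. This constant is positive when $r=0$ and the boundary value is $g^2$. Hence there is exactly one $b$ for which the solution with boundary value $f_0+bg^2$ tends to zero. Call this solution $\mathcal G(r,f_0)$.

We have to solve $f=\mathcal G(r-Q^{-1}W_\s f,f_0)$. The map $f\mapsto\mathcal G(Q^{-1}W_\s f,0)$ is compact on the space of bounded continuous functions, by the uniform decay and parabolic estimates. Any solution lies in $\cS$ by parabolic regularity. For $r=0$ and $f_0=0$ the only solution is zero, by Lemma \ref{sign}. The Fredholm alternative completes the proof.
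\end{proof}

\subsection{Approximate solutions}

We look for $\psi^a=\psi^e+\psi^p$ of the form
\begin{equation}\label{ansatz}
\psi^e=\sum_{j=0}^{31}\e^j(a_j\phi_*+h_j),\qquad\psi^p=\chi(y)\sum_{j=0}^{31}\e^{j+1}\psi^p_j(s,Y),
\end{equation}
where $a_0=a$, $h_0=0$, the $h_j$ are harmonic in $\Omega$, and $\psi_j^p\in\cS$. The Euler part has the constant vorticity $a^e=\sum\e^ja_j$, so $\cE(\psi^e)=0$.

\begin{Proposition}\label{approx}
There is $\psi^a$ of the form (\ref{ansatz}), with $\p_Y\psi_0^p=u_p$, which satisfies the boundary conditions in (\ref{vort}) and $\|\cE(\psi^a)\|_{L^\infty}\le C\e^{30}$.
\end{Proposition}

\begin{proof}
Put $\Phi_j=h_{j+1}(s,0)+a_jmY+\psi_j^p$. By Taylor's formula, the coefficient of $\e^j$ in $\e^{-1}\psi^a(s,\e Y)$ is $\Phi_j$ plus a polynomial in $Y$. This polynomial is determined by $a_0,\dots,a_{j-1}$ and $h_0,\dots,h_j$, and it vanishes for $j=0$. The boundary conditions are
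\[
\Phi_j(s,0)=0,\qquad\p_Y\Phi_0(s,0)=g,\qquad\p_Y\Phi_j(s,0)=-\p_yh_j(s,0)\quad(j\ge1).
\]
The leading term of $\e\cE(\psi^a)$ is $-\p_Y\mathcal N(\Phi_0)$, where
\[
\mathcal N(\Psi)=\Psi_Y\Psi_{sY}-\Psi_s\Psi_{YY}-\Psi_{YYY}.
\]
If $\Psi_Y>0$ and $w(s,\Psi)=\Psi_Y^2$, the von Mises identity is $2\mathcal N(\Psi)=(w_s-\sqrt w\,w_{\s\s})(s,\Psi)$. So $\mathcal N(\Psi_0)$ does not depend on $Y$, and we take $\Phi_0=\Psi_0$. This determines $\psi_0^p$ and the boundary value of $h_1$. Linearizing the von Mises identity at $\Psi_0$, we get
\[
2\mathcal N'(\Psi_0)\Phi=\cP f,\qquad f=2(Q\Phi_Y+W\Phi)=2Q^2\,\p_Y(\Phi/Q),
\]
where functions of $Y$ and of $\s$ are identified through $\s=\Psi_0(s,Y)$.

Let $1\le j\le30$. The coefficient of $\e^j$ in $\e\cE(\psi^a)$ is $G_j-\p_Y\mathcal N'(\Psi_0)\Phi_j$, where $G_j$ is known from the previous steps. Since $\cE(\psi^e)=0$, this coefficient lies in $\cS$ for every choice of the terms in (\ref{ansatz}). The choice $\Phi_j=0$ shows that $G_j\in\cS$. By Proposition \ref{linear} there are $\hat f\in\cS$ and $a_j\in\mathbb R$ with
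\[
\cP\hat f=-2\int_Y^\infty G_j\,dY',\qquad\hat f(s,0)=-2g\,\p_yh_j(s,0)-\frac{2a_j}a\,g^2 .
\]
We put $f=\hat f+(a_j/a)f_*$ and $\Phi_j=Q\int_0^Yf/(2Q^2)\,dY'$. By (\ref{fstar}), $\Phi_j$ cancels the coefficient of $\e^j$ and satisfies the boundary conditions. Moreover $\Phi_j-a_jmY$ is the sum of a function of $s$ and an element of $\cS$. These define $h_{j+1}$ and $\psi_j^p$.

Finally we take $a_{31}=0$ and $\psi^p_{31}=-Ye^{-Y}\p_yh_{31}(s,0)$, so that the boundary conditions hold exactly. Each term of $\cE(\psi^a)-\cE(\psi^e)$ contains a rapidly decreasing factor. Hence the Taylor remainders and the derivatives of $\chi$ contribute $O(\e^{30})$.
\end{proof}

We write $\bu^a=\nabla^\perp\psi^a$ and $\omega^a=-\Delta\psi^a$. For $y\le y_0$, both $\psi^a_y$ and $\psi^e_y$ lie between two positive constants.

\section{Nonlinear stability estimate of error equations}

Consider smooth functions $\psi$, indexed by a sequence $\e\to0$, which satisfy the boundary conditions in (\ref{vort}). They need not solve the equation. We keep the notation of Section 2, with $h=y_0$. We call the sequence \emph{admissible} if there are $\kappa,M>0$ such that:

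\smallskip
(H1) $\psi_y\ge\kappa$ for $y\le y_0$, $\ \kappa d\le\psi\le M(d+\e)$ in $\Omega$, $\ q\le M$ for $d\ge M\e$, and $\oint_{\Gamma_c}q\,dl\le M$ for $c\le c_*$;

(H2) $\e|\omega|\le C(\s_0)$ in $\Omega_{\s_0\e}$, for every $\s_0>0$;

(H3) $\psi\to a\phi_*$ uniformly, and $\bu(s,\e Y)\to\p_Y\Psi_0\,\bt$ in $L^2_{loc}(\HH)$.

\begin{Proposition}\label{stab}
For an admissible sequence, and all sufficiently small $\e$ in it,
\begin{equation}\label{stabineq}
\|\nabla^2(\psi-\psi^a)\|_2\le\e^{-7}\|\cE(\psi)-\cE(\psi^a)\|_2 .
\end{equation}
\end{Proposition}

The proof occupies this section. We suppose that (\ref{stabineq}) fails along a subsequence, and pass to further subsequences without comment.

\subsection{Error equations}

Put $Y=d/\e$ in all of $\Omega$. We use the norm $\|f\|_*=\e^{-1/2}\|f\|_2$, which near the wall is equivalent to that of $L^2(ds\,dY)$. Its restriction to a set $E$ is $\|f\|_{*,E}$. The letter $\mathrm e$ denotes a weight bounded by $C_j(1+Y)^{-j}$ for every $j$. Let
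\begin{gather*}
\varphi=\psi-\psi^a,\qquad N=\e^{\frac12}\|\nabla^2\varphi\|_2>0,\qquad R=\cE(\psi)-\cE(\psi^a),\\
\Phi=\frac\varphi{\e N},\qquad Z=\frac{\bu-\bu^a}N,\qquad\Theta=\frac{\e(\omega-\omega^a)}N=-\e^2\Delta\Phi .
\end{gather*}
We do not assume that $N$ is small. Since $\varphi\in H_0^2(\Omega)$, the Hardy inequality and the failure of (\ref{stabineq}) give
\begin{equation}\label{norm}
\|\Theta\|_*=\|\e^2\nabla^2\Phi\|_*=1,\qquad\|Z/Y\|_*+\|\Phi/Y^2\|_*\le C,\qquad\|\e R/N\|_*\le\e^7 .
\end{equation}

We define $F(s,\s)$ and $B(s,\s)$ by
\[
F(s,\psi^a/\e)=-\e\Delta\psi^p,\qquad B(s,\psi^a/\e)=\psi^p/\e\qquad(y\le y_0),
\]
and extend them by zero to larger $\s$. They are bounded in $\cS$, and $F\to W$ locally with all derivatives. Moreover
\begin{equation}\label{Bpos}
1-B_\s\ge C^{-1},
\end{equation}
because $1-B_\s(s,\psi^a/\e)=\psi^e_y/\psi^a_y$. We shall evaluate $F$ and $B$ at values of $\s$ between $\psi^a/\e$ and $\psi/\e$. By (H1), these functions and their derivatives in $(s,\s)$ are then bounded by $\mathrm e$. By (H3) they vanish near $y=y_0$, and we extend them by zero to $\Omega$.

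For $G=G(s,\psi/\e)$ the chain rule gives
\begin{equation}\label{chain}
\begin{aligned}
\bu\cdot\nabla G&=J^{-1}uG_s,\\
\e^2\Delta G&=q^2G_{\s\s}-\e\omega\,G_\s-2\e J^{-1}vG_{s\s}+\e^2\big(J^{-2}G_{ss}+G_s\Delta s\big).
\end{aligned}
\end{equation}
No negative power of $\e$ appears here. Our unknown is
\[
\Xi=\frac{\e\omega-\e a^e-F(s,\psi/\e)}N=\Theta-\frac{F(s,\psi/\e)-F(s,\psi^a/\e)}N .
\]
Let $\mathcal T[\psi]=(\nabla^\perp\psi\cdot\nabla-\e^2\Delta)F(s,\psi/\e)$, so that $\mathcal T[\psi^a]=\e\cE(\psi^a)$. Then
\begin{equation}\label{Xieq}
\cL\Xi=S:=\frac{\e R}N-\frac{\mathcal T[\psi]-\mathcal T[\psi^a]}N .
\end{equation}
By (\ref{chain}) and the mean value theorem,
\begin{equation}\label{Sbound}
|\Xi-\Theta|\le\mathrm e|\Phi|,\qquad|S|\le\mathrm e\big(|\Phi|+|Z|+|\Theta|+N|Z|^2\big)+\e|R|/N .
\end{equation}

\subsection{Interior estimates}

In $\Omega_{\s_0\e}$ we have $N|\Xi|\le C(\s_0)$ by (H2). Since $q\le C+N|Z|$, it follows that
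\begin{equation}\label{qXi}
q|\Xi|\le C(\s_0)(|\Xi|+|Z|),\qquad N|Z|^2|\Xi|\le C(\s_0)|Z|^2\qquad\text{in }\Omega_{\s_0\e}.
\end{equation}
Put $E(\s)=\|\e\nabla\Xi\|_{*,\Omega_{\s\e}}$. We multiply (\ref{Xieq}) by $\eta(\psi/\e)^2\Xi$, where $\eta=0$ on $[0,\s_0/2]$ and $\eta=1$ on $[\s_0,\infty)$. The transport term vanishes, and (\ref{norm}), (\ref{Sbound}), (\ref{qXi}) give
\begin{equation}\label{E0}
E(\s_0)\le C(\s_0)\qquad\text{for every }\s_0>0 .
\end{equation}

\begin{Lemma}\label{core}
There are bounded numbers $b=b_\e$ such that $\|(1+Y)^3(\Theta-\e b)\|_*\le C$.
\end{Lemma}

\begin{proof}
Let $\s$ be large. By (H1), in $\Omega_{\s\e}$ we have $Y\ge\s/C$ and $N|Z|\le C$. Since $\s\le C/\e$, (\ref{norm}) and (\ref{Sbound}) give $\|YS\|_{*,\Omega_{\s\e}}\le C\s^{-5}$. Let $\Xi_1\in H_0^1(\Omega_{\s\e})$ solve $\cL\Xi_1=S$. The energy and Hardy inequalities give $\|\e\nabla\Xi_1\|_*\le C\s^{-5}$. We apply (\ref{decay}) to $\Xi-\Xi_1$ with $r=\sqrt{6M}\,\e$ and obtain
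\[
E(\s+3\sqrt{6M})\le\tfrac12E(\s)+C\s^{-5}.
\]
Hence $E(\s)\le C\s^{-5}$ for $1\le\s\le c_*/\e$. It follows that $\|Y^4\e\nabla\Xi\|_{*,\{Y\ge1\}}\le C$.

Let $\e b$ be the mean of $\Xi$ over $\{d>y_0/2\}$. We use the Poincar\'e inequality on this set and the weighted Hardy inequality along the normals. They give $\|Y^3(\Xi-\e b)\|_{*,\{Y\ge1\}}\le C$. Therefore
\[
\|(1+Y)^3(\Theta-\e b)\|_*\le C(1+\e|b|).
\]
Since $\int_\Omega\Theta\,dx=0$, we have $\e|b|\,|\Omega|\le\int_\Omega|\Theta-\e b|\,dx\le C\e(1+\e|b|)$. So $b$ is bounded.
\end{proof}

We put $\rho=\varphi/N-b\phi_*$. Then $-\e\Delta\rho=\Theta-\e b$ and $\rho|_{\p\Omega}=0$. By the Hardy inequality and Lemma \ref{core},
\begin{equation}\label{rho}
\|\nabla\rho\|_*\le C\|Y(\Theta-\e b)\|_*\le C,\qquad\int_\Omega|\Delta\rho|\,dx\le C .
\end{equation}

\subsection{The weak limit}

\begin{Lemma}\label{weaklim}
We have $b\to0$. Moreover $\Xi\rightharpoonup0$ in $L^2_{loc}(\HH)$, as a function of $(s,Y)$.
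\end{Lemma}

\begin{proof}
We may assume that $b\to\bar b$, and that $\Phi\rightharpoonup\bar\Phi$ in $L^2_{loc}(\HH)$ together with two derivatives in $Y$. Then $\bar\Phi=\bar\Phi_Y=0$ at $Y=0$. By (\ref{norm}) and (\ref{rho}), the functions $\bar\Phi/Y^2$, $\bar\Phi_{YY}$ and $\bar\Phi_Y-\bar bm$ belong to $L^2(\HH)$.

By (H3), $\psi/\e\to\Psi_0$ in $L^2_{loc}$. We identify functions of $Y$ and of $\s$ through $\s=\Psi_0(s,Y)$. Then
\[
Z\rightharpoonup\bar\Phi_Y\bt,\qquad\Theta\rightharpoonup-\bar\Phi_{YY},\qquad\Xi\rightharpoonup\bar\Xi=-\bar\Phi_{YY}-W_\s\bar\Phi .
\]
Put $f=2(Q\bar\Phi_Y+W\bar\Phi)$. Since $\p_Y=Q\p_\s$ and $W=-QQ_\s$, we have $f_\s=-2\bar\Xi$.

By (\ref{chain}), each term of $(\mathcal T[\psi]-\mathcal T[\psi^a])/N$ is the product of $\Phi$, $Z$ or $\Theta$ with a factor which converges strongly in $L^2_{loc}$. For the quadratic term this follows from $(q^2-|\bu^a|^2)/N=Z\cdot(\bu+\bu^a)$ and (H3). The limit of $S$ is therefore
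\[
\bar S=W_\s\bar\Phi_{YY}+(2QW_{\s\s}-W_s)\bar\Phi_Y-(QW_{s\s}-Q^2W_{\s\s\s}+WW_{\s\s})\bar\Phi .
\]
Substituting $W_s=(QW_\s)_\s$, we find that $\bar S=Q\,\p_\s\big(W_\s f/(2Q)\big)$.

We now pass to the limit in (\ref{weak}) with $\xi=\Xi$, writing all integrals in the variables $(s,Y)$. By (\ref{E0}), $\e\nabla\Xi$ is bounded in $L^2$ on the support of $\eta(s,\psi/\e)$, and on every set $\{Y\ge Y_1\}$ with $Y_1>0$. The factors $u\eta_s$ and $\eta_\s\nabla\psi$ converge strongly in $L^2$ to $Q\eta_s$ and $Q\eta_\s\bn$, which vanish near $Y=0$. We obtain
\[
\bar\Xi_s-(Q\bar\Xi_\s)_\s=\p_\s\Big(\frac{W_\s f}{2Q}\Big),\qquad\text{that is,}\qquad\p_\s\cP f=0 .
\]
Let $\hat f=f-(\bar b/a)f_*$. By (\ref{fstar}), $\hat f$ and $\hat f_\s$ belong to $L^2(\HH)$, and $\cP\hat f$ does not depend on $\s$. Testing with $\eta(s,\s-L)$ and letting $L\to\infty$, we get $\cP\hat f=0$. The boundary value of $\hat f$ is $-2(\bar b/a)g^2$. So $\hat f$ is smooth, and it vanishes by Lemma \ref{sign}. Thus $\bar b=0$, $f=0$ and $\bar\Xi=0$.
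\end{proof}

\subsection{Strong convergence}

\begin{Lemma}\label{strong}
We have $\|\mathrm e\Phi\|_*+\|\mathrm eZ\|_*+\|\nabla\rho\|_*\to0$.
\end{Lemma}

\begin{proof}
Lemma \ref{compact} applies to $\Xi$, by (\ref{Sbound}), (\ref{qXi}), (\ref{E0}) and (H3). Its limit in the variables $(s,\s)$ is zero, by Lemma \ref{weaklim} and (H3). In view of (H1),
\begin{equation}\label{Xi0}
\Xi\to0\quad\text{in }L^2(\T\times(Y_1,L);ds\,dY),\qquad0<Y_1<L .
\end{equation}

We transfer this to $\Phi$ by a Carleman inequality with linear weight. Let $\Delta_\e=\p_Y^2+\e^2\p_s^2$. If $f=f_Y=0$ at $Y=0$ and at $Y=L$, and $\lambda>0$, then
\begin{equation}\label{carl}
\lambda\|e^{-\lambda Y}f\|_{L^2(\T\times(0,L))}\le\sqrt L\int_0^Le^{-\lambda Y}\|\Delta_\e f\|_{L^2(\T)}\,dY .
\end{equation}
Indeed, consider one Fourier mode, on which $\e^2\p_s^2=-\xi^2$ with $\xi\ge0$. The function $T=(\p_Y+\lambda+\xi)(e^{-\lambda Y}f)$ vanishes at both ends and satisfies $(\p_Y+\lambda-\xi)T=e^{-\lambda Y}\Delta_\e f$. We integrate from $0$ if $\lambda\ge\xi$, and from $L$ otherwise. This gives $\sup|T|\le\|e^{-\lambda Y}\Delta_\e f\|_{L^1}$. Also $\|T\|_{L^2}\ge\lambda\|e^{-\lambda Y}f\|_{L^2}$. Summing over the modes with Minkowski's inequality, we get (\ref{carl}).

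For bounded $Y$, (\ref{norm}) gives $\Delta_\e\Phi=-\Theta+O(\e)$ in $L^2$, and $|\Theta|\le|\Xi|+C|\Phi|$. By (\ref{Xi0}) and $\|\Xi\|_*\le C$, we have $\int_0^L\|\Xi\|_{L^2(\T)}dY\to0$. Let $\eta(Y)$ be a cut-off equal to $1$ on $[0,L-1]$ and to $0$ near $L$. We apply (\ref{carl}) to $\eta\Phi$. For large $\lambda$ the term $C\eta|\Phi|$ is absorbed by the left side. So
\[
\|e^{-\lambda Y}\eta\Phi\|_{L^2}\le C(L)e^{-\lambda(L-1)}+o(1).
\]
Hence $\limsup\|\Phi\|_{L^2(\T\times(0,L-2))}\le C(L)e^{-\lambda}$. Letting $\lambda\to\infty$, we get $\Phi\to0$ in $L^2_{loc}(\HH)$. Interpolation with (\ref{norm}) gives $Z\to0$ in $L^2_{loc}(\HH)$, and (\ref{norm}) controls the tails of $\mathrm e\Phi$ and $\mathrm eZ$.

Finally, $\|Y(\Theta-\e b)\|_*\to0$. Indeed, the region $Y<Y_1$ contributes at most $CY_1$ and the region $Y>L$ at most $CL^{-2}$, by Lemma \ref{core}. In between we use (\ref{Xi0}) and (\ref{Sbound}). So $\|\nabla\rho\|_*\to0$ by (\ref{rho}).
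\end{proof}

\subsection{Nonlinear energy estimate}

It remains to show that $\Theta$ cannot concentrate at the wall. We use the multiplier
\[
\phi=\psi-\e B(s,\psi/\e)-\psi^e=\varphi-\e\big[B(s,\psi/\e)-B(s,\psi^a/\e)\big].
\]
It belongs to $H^2_0(\Omega)$ and satisfies $|\phi|\le C|\varphi|$. By (\ref{norm}),
\begin{equation}\label{energy}
-\e^2\int_\Omega(\omega-\omega^a)\Delta\phi\,dx+\mathcal I=\int_\Omega R\phi\,dx=o(\e N^2),
\end{equation}
where $\mathcal I=\int_\Omega(\bu\cdot\nabla\omega-\bu^a\cdot\nabla\omega^a)\phi\,dx$.

\smallskip
\noindent{\bf Diffusion term.} By (\ref{chain}),
\[
-\e\Delta\phi/N=\big(1-B_\s(s,\psi/\e)\big)\Theta+O\big(\mathrm e(|\Phi|+|Z|+N|Z|^2)\big).
\]
We claim that
\begin{equation}\label{cubic}
\frac1\e\int_\Omega\mathrm e\,N|Z|^2|\Theta|\,dx\to0 .
\end{equation}
In $\Omega_{\s_0\e}$ we have $N|\Theta|\le C(\s_0)$, so this part tends to zero by Lemma \ref{strong}. For the rest we adapt the proof of Maz'ya's truncation inequality for nonnegative functions \cite{Ma}. The field $|\nabla\varphi|^2\nabla\varphi/\psi$ vanishes on the wall, so its divergence has zero integral. Since $\nabla\psi=\nabla\varphi+O(1)$, this gives
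\[
\int_\Omega\frac{|\nabla\varphi|^4}{\psi^2}dx\le C\int_\Omega\frac{|\nabla\varphi|^2}\psi\Big(|\nabla^2\varphi|+\frac{|\nabla\varphi|}\psi\Big)dx .
\]
By $\psi\ge\kappa d$ and the Hardy inequality, $\||\nabla\varphi|^2/\psi\|_2\le C\|\nabla^2\varphi\|_2$. Outside $\Omega_{\s_0\e}$ we have $\psi\le\s_0\e$. Therefore
\[
\|N|Z|^2\|_{*,\Omega\setminus\Omega_{\s_0\e}}\le C\s_0 .
\]
As $\s_0$ is arbitrary, (\ref{cubic}) follows. From (\ref{norm}), (\ref{Bpos}), (\ref{cubic}) and Lemma \ref{strong} we conclude that
\begin{equation}\label{diff}
-\e^2\int_\Omega(\omega-\omega^a)\Delta\phi\,dx\ge\big(C^{-1}-o(1)\big)\e N^2 .
\end{equation}

\smallskip
\noindent{\bf Convective term.} We integrate by parts and use $\bu\cdot\nabla\psi=0$ and (\ref{chain}). This gives $\mathcal I=T_1+T_2+T_3$, where
\[
T_1=\e\iint\e\omega\,u\,B_s(s,\psi/\e)\,ds\,dY,\quad T_2=\int_\Omega\omega\,\bu\cdot\nabla\psi^e\,dx,\quad T_3=-\int_\Omega\phi\,\bu^a\cdot\nabla\omega^a\,dx .
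\]
Replace $\psi$ by $\psi^a+t\varphi$, and regard these quantities as functions of $t\in[0,1]$. The definition of $\mathcal I$ shows that $\mathcal I(0)=\mathcal I'(0)=0$. So $\mathcal I(1)$ is the sum of the Taylor remainders
\[
\widehat T_i=T_i(1)-T_i(0)-T_i'(0).
\]
The integrand of $T_1$ is linear in $\omega$ and linear in $u$. Also $|\bu^a\cdot\nabla\omega^a|\le\mathrm e/\e$ by (\ref{chain}), and the Taylor remainder of $\phi$ is $O(\e N^2\Phi^2)$. Hence
\[
|\widehat T_1|+|\widehat T_3|\le\e N^2\iint\mathrm e\,(|\Theta|+|\Phi|)(|Z|+|\Phi|)\,ds\,dY=o(\e N^2).
\]
The term $T_2$ is a quadratic polynomial in $t$. Since $\int_\Omega\nabla^\perp\varphi\cdot\nabla\psi^e\,dx=0$,
\[
\widehat T_2=-\int_\Omega\Delta\varphi\,\nabla^\perp\varphi\cdot\nabla\psi^e\,dx=-N^2\int_\Omega\Delta\rho\,(\nabla^\perp\rho+b\bu_*)\cdot\nabla\psi^e\,dx .
\]
We have $\bu_*\cdot\nabla\psi^e=O(\e)$ in $\Omega$. On the wall, $\psi^e_s=O(\e)$ and $|\nabla\rho|=|b|m$. So (\ref{rellich}), (\ref{rho}) and Lemmas \ref{weaklim} and \ref{strong} give
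\[
|\widehat T_2|\le C\e N^2\big(\|\nabla\rho\|_*^2+b^2+|b|\big)=o(\e N^2).
\]
Thus $\mathcal I=o(\e N^2)$. This contradicts (\ref{energy}) and (\ref{diff}), and Proposition \ref{stab} is proved. \qed

\section{Proof of Theorem \ref{main}}

\begin{proof}
The uniqueness for (\ref{Pr}) is Proposition \ref{uniq}, and part (i) follows from Proposition \ref{limit}. Assume now that (\ref{Pr}) has a solution.

Every sequence of $\kappa$-attached solutions with $\e\to0$ has an admissible subsequence. Indeed, (H1) follows from (\ref{basic}), (\ref{psid}) and Lemma \ref{outer}, and (H2) from Lemma \ref{vorticity}. Condition (H3) follows from Lemma \ref{outer} and Propositions \ref{limit} and \ref{uniq}. So (\ref{stabineq}) holds for all $\kappa$-attached solutions once $\e$ is small. By Proposition \ref{approx}, the error $\varphi=\psi-\psi^a$ satisfies
\begin{equation}\label{H2}
\|\varphi\|_{H^2}\le C\e^{23}.
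\end{equation}

We write $\cE(\psi^a+\varphi)=\cE(\psi^a)+\mathcal A\varphi+\mathcal B(\varphi,\varphi)$, where
\[
\mathcal A\varphi=\e^2\Delta^2\varphi-\bu^a\cdot\nabla\Delta\varphi+\nabla^\perp\varphi\cdot\nabla\omega^a,\qquad\mathcal B(\varphi_1,\varphi_2)=-\nabla^\perp\varphi_1\cdot\nabla\Delta\varphi_2 .
\]
By Sobolev embedding, $\|\mathcal B(\varphi_1,\varphi_2)\|_2\le C\|\varphi_1\|_{H^2}\|\varphi_2\|_{H^4}$. Since $|\nabla\omega^a|\le C\e^{-2}$, the elliptic estimate for $\Delta^2$ and interpolation give
\begin{equation}\label{H4}
\|\varphi\|_{H^4}\le C\e^{-2}\|\mathcal A\varphi\|_2+C\e^{-4}\|\varphi\|_{H^2},\qquad\varphi\in H^4\cap H_0^2 .
\end{equation}
For an attached solution, (\ref{H2}) and (\ref{H4}) yield $\|\varphi\|_{H^4}\le C\e^{19}+C\e^{21}\|\varphi\|_{H^4}$. So $\|\varphi\|_{H^4}\le C\e^{19}$. The estimates in (ii) now follow from (\ref{ansatz}) and $H^4\subset C^2$.

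We claim that, for small $\e$,
\begin{equation}\label{lin}
\|\varphi\|_{H^4}\le C\e^{-11}\|\mathcal A\varphi\|_2\qquad\text{for all }\varphi\in H^4\cap H_0^2 .
\end{equation}
By (\ref{H4}) it suffices to prove $\|\nabla^2\varphi\|_2\le2\e^{-7}\|\mathcal A\varphi\|_2$ for smooth $\varphi$. Suppose that this fails for $\varphi_\e$ along a sequence $\e\to0$. If the numbers $t_\e>0$ are small enough, then $\psi^a+t_\e\varphi_\e$ is admissible and violates (\ref{stabineq}). This proves (\ref{lin}).

If $\varphi_1$ and $\varphi_2$ are the errors of two attached solutions, then (\ref{lin}) gives
\[
\|\varphi_1-\varphi_2\|_{H^4}\le C\e^{-11}\|\mathcal B(\varphi_1,\varphi_1)-\mathcal B(\varphi_2,\varphi_2)\|_2\le C\e^8\|\varphi_1-\varphi_2\|_{H^4}.
\]
So $\varphi_1=\varphi_2$.
\end{proof}

\begin{Remark}\label{exist}
The operator $\mathcal A:H^4\cap H_0^2\to L^2$ has index zero, so it is invertible by (\ref{lin}). The map $\varphi\mapsto-\mathcal A^{-1}(\cE(\psi^a)+\mathcal B(\varphi,\varphi))$ is then a contraction of the ball $\|\varphi\|_{H^4}\le\e^{15}$. Its fixed point gives a solution which is $\kappa$-attached if $\kappa<\inf Q$ and $\e$ is small.
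\end{Remark}

\begin{proof}[Proof of Corollary \ref{disk}]
On the unit disk $\bu_*=\frac12(-x_2,x_1)$ and $m=\frac12$, so (\ref{Pr}) becomes $2Q_s=(Q^2)_{\s\s}$. As in \cite{B,W}, the function $\int_\T Q^2ds$ is affine in $\s$ and bounded, hence constant. Thus $a^2/4=\frac1{2\pi}\int g^2ds$, and Theorem \ref{main} gives the convergence. When $g$ is close to a constant, the solution of \cite{FGLT} is uniformly close to a rigid rotation. It is therefore attached, and uniqueness applies.
\end{proof}

\section{Proof of Theorem \ref{sep}}

\begin{proof}
By Theorem \ref{main}(i), it suffices to show that (\ref{Pr}) has no solution when $b$ is small. Suppose that it has one. In this proof all constants are independent of $b$. We parametrize the wall by $(\cos t,b\sin t)$ and put $\varrho=(\sin^2t+b^2\cos^2t)^{1/2}$. Then $ds=\varrho\,dt$ and $m=b\varrho/(1+b^2)$. So $am=A\varrho$ for some $A>0$, and $V=Q^2-A^2\varrho^2$ satisfies
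\[
V_t=DV_{\s\s},\qquad D=\varrho\,Q,\qquad V(t,0)=1-A^2\varrho^2 .
\]
Since $V\to0$ as $\s\to\infty$, the maximum principle on half-cylinders shows that
\begin{equation}\label{zero}
V(\cdot,\s)\text{ has a zero for every }\s\ge0,\qquad\sup_{\s\ge L}|V|\le\osc V(\cdot,L).
\end{equation}
In particular $A\ge1$ and $|V|\le A^2$. We shall contradict the first statement in (\ref{zero}).

{\bf Step 1:} {\it Uniform bounds.} We have $\int_\T Q(Q^2)_{\s\s}ds=0$ and $Q(Q^2)_{\s\s}=\frac23(Q^3)_{\s\s}-2QQ_\s^2$. Multiplying by $\s$ and integrating, we get
\[
A^3\int_0^{2\pi}\varrho^4dt+3\iint\s\,QQ_\s^2\,ds\,d\s=\int_0^{2\pi}\varrho\,dt .
\]
Hence $A\le C$, $Q\le C$ and $\iint\s QV_\s^2\,ds\,d\s\le C$. The Caccioppoli inequality for $(V_\s)_s=(QV_{\s\s})_\s$ gives $\int_L^{2L}\int_\T QV_{\s\s}^2\,ds\,d\s\le CL^{-3}$. We average the bound $\osc V(\cdot,\s)\le\int_\T Q|V_{\s\s}|\,ds$ over $(L,2L)$ and use (\ref{zero}). This gives $|V|\le C\s^{-2}$. Therefore
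\begin{equation}\label{Dd}
|D-A\varrho^2|\le|V|^{\frac12}\le C/\s .
\end{equation}

{\bf Step 2:} {\it Positivity after the tip.} Let $U=V+A^2b^2$. It solves the same equation as $V$, and $U(0,\cdot)=Q^2(0,\cdot)>0$. Fix $t_1\in(0,\pi/6)$ such that $V(t,0)\ge\frac12$ on $[0,3t_1]$ for all small $b$. By the maximum principle,
\begin{equation}\label{Upos}
U\ge0\qquad\text{for }t\in[0,3t_1],\ \text{and likewise for }t\in[\pi,\pi+3t_1].
\end{equation}
On $[t_1,3t_1]$ we have $Q^2=U+A^2(1-b^2)\sin^2t\ge C^{-1}$, so the equation is uniformly parabolic there. By the boundary H\"older estimate and the Harnack inequality, for each $L>0$ there is $c_L>0$ with
\[
U(2t_1,\s)\ge c_L\qquad\text{for }L\le\s\le L+2 .
\]

{\bf Step 3:} {\it The positive part dominates for large $\s$.} Let $c_1=\int_{2t_1}^{3t_1}\sin^2t\,dt$, and let $\delta>0$ be small. By (\ref{Dd}) there is $L$ such that $|D-A\varrho^2|\le\delta$ for $x:=\s-L\ge0$. Put
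\[
\tau_-(t)=\int_{2t_1}^t(A\varrho^2-\delta)_+\,dt',\qquad\tau_+(t)=\int_{3t_1}^t(A\varrho^2+\delta)\,dt' .
\]
Then $\tau_--\tau_+\ge c_1-2\pi\delta$ on $[3t_1,\pi]$. The function $\zeta(x)=(x(2-x))_+^3$ is $C^2$, and for $\lambda\ge1$ it satisfies $\zeta''\ge-10\zeta$ and $\zeta''-2\lambda\zeta'\ge-19\lambda^2\zeta$. Define
\begin{align*}
S_-&=c_L\exp\big(-\lambda x+\lambda^2\tau_--C_1(1+\delta\lambda^2)t\big)\,\zeta(x-2\lambda\tau_-),\\
S_+&=A^2\exp\big(-\lambda x+\lambda^2\tau_+\big).
\end{align*}
Since $D\le\tau_+'$, the function $S_+$ is a supersolution. Since $0\le D-\tau_-'\le2\delta$,
\[
(\p_t-D\p_x^2)S_-\le\big(10\tau_-'+38\delta\lambda^2-C_1(1+\delta\lambda^2)\big)S_-\le0
\]
for a constant $C_1$ independent of $\delta$ and $\lambda$. We now fix $\delta$ so that $(2+C_1)\pi\delta\le c_1/2$.

By Step 2 and the comparison principle, $U\ge S_-$ for $t\in[2t_1,3t_1]$ and $x\ge0$. On $x=0$ we have $U+S_+\ge0$ for $t\ge3t_1$. So $U\ge S_--S_+$ for $t\in[3t_1,\pi]$ and $x\ge0$. At a given point $(t,x)$ with $x$ large, we choose $\lambda=(x-1)/(2\tau_-(t))$, which is comparable to $x$. At this point
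\[
S_-/S_+\ge c_LA^{-2}e^{-C_1\pi}\exp(c_1\lambda^2/2).
\]
Hence there are $X,c_2>0$ such that $U\ge c_2$ for $t\in[3t_1,\pi]$ and $x\in[X,X+2]$.

For $t\in[\pi,\pi+3t_1]$ we use (\ref{Upos}) and compare $U$ with the subsolution $c_2e^{-C(t-\pi)}\zeta(x-X)$. Altogether, $U\ge c_3>0$ at $x=X+1$ for $t\in[3t_1,\pi+3t_1]$. The same argument applies with $t$ shifted by $\pi$. So $V\ge c_3-A^2b^2$ on the whole circle $\s=L+X+1$. For small $b$ this contradicts (\ref{zero}).
\end{proof}

\section{Appendix}

{\bf Decaying periodic solutions of a parabolic equation.}

\begin{proof}[Proof of Lemma \ref{sign}]
We may assume that $f(\cdot,0)\ge0$. By parabolic estimates, $f_s$ and $f_{\s\s}$ belong to $L^2(\HH)$. We call a connected component $O$ of $\{f\ne0\}\subset\HH$ \emph{free} if it does not meet $\{\s=0\}$. For a free component, $h=|f|1_O$ is a locally Lipschitz subsolution which vanishes at $\s=0$. With $\mu=D_\infty/D$,
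\[
\frac d{ds}\int_0^\infty\mu h^2d\s+2D_\infty\int_0^\infty h_\s^2\,d\s=\int_0^\infty(\mu_s+2\mu\beta)h^2d\s .
\]
The coefficient on the right lies in $\cS$. By the Hardy inequality there are $L,c,C>0$, independent of $O$, such that
\begin{equation}\label{nodal}
\frac d{ds}\int_0^\infty\mu h^2d\s+c\int_0^\infty h_\s^2\,d\s\le C\int_0^Lh^2d\s .
\end{equation}

{\bf Step 1:} {\it There are finitely many free components.} The local $L^2$-$L^\infty$ estimate and the Poincar\'e inequality give $\sup_{\s\le L}h^2\le C\|h_\s\|^2_{L^2(\HH)}$. Integrating (\ref{nodal}) over $\T$, we get
\[
\|h_\s\|^2_{L^2(\HH)}\le C\,|O\cap\{\s<L\}|\,\|h_\s\|^2_{L^2(\HH)}.
\]
So each free component occupies an area at least $1/C$ in $\T\times(0,L)$.

{\bf Step 2:} {\it Each free component contains a simple closed curve which winds around the cylinder.} Otherwise $O$ lifts homeomorphically to a subset $\tilde O$ of $\mathbb R\times(0,\infty)$. The function $\tilde h=|f|1_{\tilde O}$ is square integrable and satisfies (\ref{nodal}) for $s\in\mathbb R$. Let $l(s)$ be the measure of the slice of $\tilde O\cap\{\s<L\}$. Then $l\in L^1\cap L^\infty(\mathbb R)$, and on each slice
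\[
\int_0^L\tilde h^2d\s\le2\,l(s)\,\|\tilde h\|_{L^2}\|\tilde h_\s\|_{L^2}.
\]
Hence $\frac d{ds}\int\mu\tilde h^2d\s\le Cl^2\int\mu\tilde h^2d\s$. The integral tends to zero along a sequence $s\to-\infty$. Gronwall's inequality gives $\tilde h=0$, which is absurd.

{\bf Step 3:} {\it Conclusion.} Suppose that $f\not\equiv0$. We claim that $f$ has a strict sign for large $\s$. If there is no free component, then $f\ge0$, and the claim follows from the strong maximum principle and periodicity. Otherwise we choose a curve as in Step 2 in each free component. These curves are disjoint, so there is a highest one, $\Gamma$. A component which has the opposite sign to $f|_\Gamma$ and contains a point above $\Gamma$ would lie entirely above $\Gamma$. It would be free, and its curve would be higher. So $f$ does not change sign above $\Gamma$, and the strong maximum principle proves the claim.

For large $\s$, the function $z(\s)=\int_\T D_\infty f\,ds$ is therefore nonzero, and
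\[
|z''|=\Big|\int_\T(\mu_s+\mu\beta)f\,ds\Big|\le C\s^{-4}|z| .
\]
Since $z\in H^2(0,\infty)$, both $z$ and $z'$ tend to zero. Integrating twice from infinity, we get $\sup_{\s\ge L'}|z|\le C(L')^{-2}\sup_{\s\ge L'}|z|$ for large $L'$. So $z=0$ for large $\s$, a contradiction.
\end{proof}

\end{document}
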